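\documentclass[11pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Tbb}{\mathbb{T}}
\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Ebb}{\mathbb{E}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\hatna}{\widehat{\nabla}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{The size effect for stress concentration in random composites of closely spaced hard inclusions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a linearly elastic body containing hard circular or spherical inclusions, placed at random with no lower bound on their mutual distances. We determine how the largest stress, averaged over a region of the size of one inclusion, grows with the size $L$ of the sample. Up to powers of $\log\log L$ it is $(\log L)^\gamma$. In two dimensions $\gamma=1$. In three dimensions $\gamma=1/2$ if the inclusions are disjoint, and $\gamma=3/2$ if they may overlap. The result holds for Mat\'ern hard-core processes of every intensity and for the Poisson model throughout its subcritical phase. We also determine the tail of the distribution of the local stress. The lower bounds come from slightly kinked chains of nearly touching inclusions, which deliver the energy of a large region to a few inclusions. The upper bounds are proved by the variational principle and Talagrand's inequality, and require no homogenization theorem.
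\end{abstract}

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Damage in a reinforced composite starts where the stress is largest, and the stress is large where hard inclusions come close to each other. A real sample contains a great number of inclusions in irregular positions. The question behind the study of stress concentration, going back to the damage analysis of fiber composites in \cite{BASL}, is therefore how large the stress becomes somewhere in such a sample.

For two inclusions at distance $\epsilon$ the theory is well developed. Bao, Li and Li \cite{BLL1,BLL2} bounded the gradient of the solution to the Lam\'e system by $\epsilon^{-1/2}$ in two dimensions and by $|\epsilon\log\epsilon|^{-1}$ in three. Kang and Yu \cite{KY} described the planar singularity by explicit singular functions and showed that the rate $\epsilon^{-1/2}$ is attained. Further lower bounds are in \cite{Li}, cavities and inclusions of finite stiffness are treated in \cite{LZ}, and \cite{DY} is a recent survey. In all these problems the energy stays bounded as $\epsilon\to0$. So the stress averaged over a region of the size of an inclusion, which measures the energy available for damage on that scale, does not blow up. Its growth is a many-body effect.

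Much less is known about many inclusions. For scalar networks, Duxbury, Beale and Leath \cite{DBL,BD} and Machta and Guyer \cite{MG} argued heuristically that the largest field in a sample of size $L$ is produced by rare defects and grows like a power of $\log L$. This is called the size effect. On the rigorous side, Duerinckx and Gloria \cite{DG1} proved moment bounds for the stress in random media with rigid inclusions which are uniformly separated. Without uniform separation, homogenization was established in \cite{Due,DG2}. To our knowledge the size effect has not been determined for an elastic composite of closely spaced hard inclusions.

This paper determines it in two and three dimensions. We show that the largest locally averaged stress is $(\log L)^\gamma$, up to powers of $\log\log L$, with the following exponents:
\begin{equation}\label{gamma}
\begin{array}{c|cc}
\gamma & d=2 & d=3\\ \hline
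\text{disjoint inclusions} & 1 & 1/2\\
\text{overlapping inclusions} & 1 & 3/2
\end{array}
\end{equation}
They depend neither on the elasticity tensor, nor on the applied strain, nor on the intensity of the inclusions.

The exponents have a mechanical explanation. A straight chain of $n$ inclusions which cannot change its length stores an energy of order $n^d$, up to a logarithm. If the chain has a kink of angle $n^{1-d/2}$, the kink acts as a toggle joint and moves sideways by $n^{d/2}$. The local stress is then of order $n^{d/2}$. For this to happen the contacts in the chain must be stiff. The stiffness of a gap of width $\epsilon$ is of order $\epsilon^{-1/2}$ in two dimensions, as in the formula of Flaherty and Keller \cite{FK}, but only of order $|\log\epsilon|$ in three. Accordingly, up to logarithms in the exponent, such a chain has probability $e^{-n}$ in the plane and $e^{-n^3}$ in space. If the inclusions may overlap, only the joints need narrow gaps, and the probability in space is again $e^{-n}$. Equating these probabilities with $L^{-d}$ gives \eqref{gamma}.

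The larger part of the work is to prove that no other arrangement does better. We compare a given configuration with a typical one, chosen by Talagrand's inequality \cite{Tal} so that the two differ little where it matters. Several ingredients are borrowed. Clusters of close inclusions were used in this context in \cite{DG2}. We use the hole-filling technique of Widman \cite{Wid} and the ball construction of Jerrard and Sandier, see \cite{SS}. The idea of closing a concentration estimate by hole-filling is due to Gloria, Neukamm and Otto \cite{GNO}. Here it is applied directly to the local energy, so that the only a priori information needed is the bound on the total energy.

The paper has four sections and an appendix. In section \ref{sec:prob} we formulate the problem, state the main results and collect preliminaries. Section \ref{sec:upper} contains the upper bounds. In section \ref{sec:lower} we construct the kinked chains and prove that the upper bounds are optimal. The appendix contains the estimates on the random geometry.

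The constants $C$ and $c$ depend only on $d$, the elasticity tensor, the applied strain and the law of the inclusions, and never on $L$. We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ if also $b\lesssim a$. The $L^2$ norm over a set $U$ is denoted by $\|\cdot\|_U$, and $U$ is omitted when it is the whole sample.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Problem formulation and preliminaries}\label{sec:prob}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We first describe the composite and state the main results. We then group the inclusions into clusters, and record what is needed about the narrow region between two inclusions.

\subsection{Elasticity with random hard inclusions: main results}

Let $d=2$ or $3$. The sample is the torus $\Tbb=\Rbb^d/L\Zbb^d$, where $L$ is a large integer. It is divided into cells $Q_z=z+[0,1)^d$, $z\in\Zbb^d/L\Zbb^d$, and we often identify a cell with $z$. We write $|x|$ for the distance from $x$ to $0$, and $B_r=B_r(0)$.

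Let $\omega$ be a Poisson process of intensity $\nu>0$ on $\Tbb$, whose points carry independent marks uniform in $[0,1]$. The inclusions are the balls $B_1(x)$, $x\in P$, and $D$ is their union. The set $P\subset\omega$ of centers is given by one of two models.
\begin{itemize}
\item[(O)] \emph{Overlapping inclusions.} Here $P=\omega$, and $\nu$ is less than the critical intensity $\nu_c$ for percolation of unit balls. We put $r_0=2$.
\item[(S)] \emph{Disjoint inclusions.} Here $\nu$ is arbitrary. Whether $x\in\omega$ belongs to $P$ is decided by a fixed translation invariant measurable rule from the marked points within a distance $r_0\ge2$ of $x$. The points of $P$ are at mutual distances greater than $2$. A point $x$ is retained whenever the points of $\omega$ within distance $r_0$ of $x$ are at mutual distances greater than $2$.
\end{itemize}
The Mat\'ern processes of types I and II are examples of (S).

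Let $\Cbb$ be a constant elasticity tensor which is positive definite on symmetric matrices, for example the Lam\'e tensor with $\mu>0$ and $d\lambda+2\mu>0$. With $\hatna$ the symmetric gradient, put
$$
\la v,w\ra=\int_\Tbb \Cbb\hatna v:\hatna w,\qquad
V=\{w\in H^1(\Tbb)^d:\ \hatna w=0 \text{ in } D\}.
$$
Korn's inequality gives $\|\nabla w\|^2\lesssim\la w,w\ra$ for $w\in H^1(\Tbb)^d$.

Fix a symmetric matrix $E\ne0$, the applied strain. A field $Ex+\varphi$ with $\varphi\in H^1(\Tbb)^d$ is \emph{admissible} if its symmetric gradient vanishes in $D$. The displacement $u=Ex+\varphi$ is the admissible field of least energy with $\int_\Tbb\varphi=0$. Equivalently,
\begin{equation}\label{EL}
\la u,w\ra=0\quad\text{for all } w\in V.
\end{equation}
Thus $\nabla\cdot\Cbb\hatna u=0$ outside $D$, and each component of $D$ moves rigidly and carries no net force or torque. An admissible field may fail to exist if a chain of inclusions winds around the torus. This very unlikely event is dealt with by a convention in subsection \ref{subsec:cluster}.

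The local stress in the cell $Q_z$ is
$$
\Sigma(z)=\|\Cbb\hatna u\|_{Q_z}.
$$
Let $\gamma$ be given by \eqref{gamma}. The main results are the following.

\begin{theorem}\label{thm:max}
In each of the models {\rm(O)} and {\rm(S)} there is $C$ such that, with probability tending to one as $L\to\infty$,
$$
\frac{(\log L)^\gamma}{(\log\log L)^{C}}\le\max_z\Sigma(z)\le(\log L)^\gamma(\log\log L)^{C}.
$$
\end{theorem}

\begin{theorem}\label{thm:tail}
In each of the models {\rm(O)} and {\rm(S)} there is $C$ such that, for $C\le s\le L^{1/300}$,
$$
\exp\big(-s^{1/\gamma}(\log s)^{C}\big)\le\Pbb\big(\Sigma(0)>s\big)\le\exp\big(-s^{1/\gamma}(\log s)^{-C}\big).
$$
\end{theorem}

The upper bounds hold also for the full gradient, that is, for
$$
X(z)=\|\nabla u\|_{Q_z}\gtrsim\Sigma(z).
$$

\subsection{Geometry of clusters}\label{subsec:cluster}

Let $\delta\in(0,1/2]$ be a small constant, fixed in Lemma \ref{lem:geom}. A \emph{cluster} is a connected component of $P$ for the relation $|x-y|<2+2\delta$. Each cluster lies in a component of the following \emph{contact graph} on $\omega$: two points are joined if their distance is in $[0,2+2\delta)$ in model (O), and if it is in $(2,2+2\delta)$ in model (S).

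For a cluster $K$, let $\widehat K$ be the union of the cells meeting $\bigcup_{x\in K}B_{r_0+3}(x)$, and let $|K|$ be the number of these cells. They are connected through faces, so $\operatorname{diam}\widehat K\lesssim|K|$. Each cell lies in boundedly many $\widehat K$. Let $\Lambda(z)$ be the largest $|K|$ with $Q_z\subset\widehat K$, or $1$ if there is no such cluster.

We adopt the convention that clusters with $|K|>\sqrt L$ are removed from $D$. By the next lemma this changes $D$ only with probability $O(e^{-c\sqrt L})$, so it has no effect on Theorem \ref{thm:max}. We denote by $\Kcal$ the set of remaining clusters.

We call $r$ \emph{regular} if $\sum_{|z|\le4r}\Lambda(z)^{2d}\le C_0r^d$. Let $\epsilon_z$ be the minimum of $1$ and the positive values of $|x-y|-2$ for $x,y\in\omega\cap B_7(z)$, and put $k_z=1+\log(1/\epsilon_z)$. The following lemma is proved in the appendix.

\begin{lemma}\label{lem:geom}
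There are $\delta$, $A$ and $C_0$ such that the following holds for large $L$.
\begin{itemize}
\item[(i)] For $s\le cL$, the probability that a component of the contact graph which meets $B_{r_0+6}(z)$ has more than $s$ points is at most $Ce^{-cs}$. Moreover, $\Pbb(\Lambda(z)>s)\le Ce^{-cs}$ and
\begin{equation}\label{typLambda}
\Pbb\big(\Lambda(z)\le A\log(2+|z|)\text{ for all }z\big)\ge9/10.
\end{equation}
\item[(ii)] Let $1\le t\le L^{1/20}$. Outside an event of probability $Ce^{-t}$, every dyadic $r\in[t^{20},L/100]$ is regular, $\Lambda(z)\lesssim t+\log(2+|z|)$ for all $z$, and
\begin{equation}\label{ksum}
\sum_z\big(k_z-A\log(2+|z|)\big)_+\lesssim t.
\end{equation}
\end{itemize}
\end{lemma}

For $K\in\Kcal$, let $\eta_K$ be a cut-off function with $|\nabla\eta_K|\le1/\delta$ which equals $1$ on the balls of $K$ and vanishes at distance $\delta$ from them. The sets $\{\eta_K>0\}$ are disjoint. For a field $w$ with mean $w_K$ over $\widehat K$, define
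$$
\Pi_Kw=\eta_K(w_K-w).
$$
Then $w+\Pi_Kw$ is constant on the balls of $K$, and it equals $w$ on all other balls. The means of $w$ over two cells of $\widehat K$ differ by at most $C|K|^{1/2}\|\nabla w\|_{\widehat K}$, as one sees by joining them by a path of cells. Hence
\begin{equation}\label{Pi}
\|\nabla\Pi_Kw\|\lesssim|K|\,\|\nabla w\|_{\widehat K}.
\end{equation}
In particular, $Ex+\sum_K\Pi_K(Ex)$ is admissible. So $u$ exists and $\|\nabla u\|^2\lesssim\sum_z\Lambda(z)^2$. By Lemma \ref{lem:geom} (i) and invariance under lattice translations,
\begin{equation}\label{energy}
\Ebb X(z)^2\lesssim1.
\end{equation}
We also have the deterministic bound $\|\nabla u\|\le L^C$.

\subsection{The narrow region between two inclusions}

The stiffness of a gap of width $\epsilon\le1$ is measured by
$$
\kappa(\epsilon)=\int_{x'\in\Rbb^{d-1},\,|x'|<1/2}\frac{dx'}{\epsilon+|x'|^2}\approx
\begin{cases}\epsilon^{-1/2},&d=2,\\ 1+\log(1/\epsilon),&d=3.\end{cases}
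$$
If an inclusion $B$ is at positive distance from the others, define
$$
\chi_B=\big(1-d_B/d_B^*\big)_+,
$$
where $d_B$ is the distance to $B$, and $d_B^*$ is the minimum of $\delta$ and the distance to the other inclusions. Then $\chi_B=1$ on $B$, and $\chi_B=0$ on the other inclusions.

\begin{lemma}\label{lem:gap}
\begin{itemize}
\item[(i)] Let two unit balls have a gap of width $\epsilon\in(0,1]$ with midpoint $p$. If $w$ coincides on them with rigid motions $\Psi_1$ and $\Psi_2$, then
$$
|\nabla\Psi_2-\nabla\Psi_1|+\kappa(\epsilon)^{1/2}|(\Psi_2-\Psi_1)(p)|\lesssim\|\hatna w\|_{B_3(p)}.
$$
\item[(ii)] Suppose that boundedly many inclusions are at distance less than $2\delta$ from $B$, with gaps of widths $\epsilon_j>0$ and midpoints $p_j$. If $|f|+|\nabla f|\le1$ within distance $1$ of $B$, then $\|\nabla(\chi_Bf)\|^2\lesssim1+\sum_j\kappa(\epsilon_j)$. If also $f(p_j)=0$ for all $j$, then $\|\nabla(\chi_Bf)\|\lesssim1$.
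\end{itemize}
\end{lemma}

\begin{proof}
Let $x'$ be the component of $x-p$ orthogonal to the line of centers. The narrow region consists of the segments parallel to this line which join the two balls and have $|x'|<1/2$. Their length is comparable to $\epsilon+|x'|^2$, and on them $|x-p|^2\lesssim\epsilon+|x'|^2$.

(i) Let $S=\|\hatna w\|_{B_3(p)}$. By Korn's inequality we may subtract a rigid motion so that $\|w\|_{H^1(B_3(p))}\lesssim S$. Then $|\nabla\Psi_j|\lesssim S$, and on each segment
$$
\frac{|(\Psi_2-\Psi_1)(p)|^2}{\epsilon+|x'|^2}\lesssim S^2+\int_{\text{segment}}|\nabla w|^2.
$$
Integrate in $x'$.

(ii) Where $0<\chi_B<1$ we have $|\nabla\chi_B|\le2/d_B^*\le4/(d_B+d_B^*)$. This is at most $C/(\epsilon_j+|x'|^2)$ in the $j$-th narrow region, and it is bounded elsewhere. Integrating over the narrow regions gives the first claim. The second follows in the same way from $|f|^2\lesssim\epsilon_j+|x'|^2$.
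\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Upper bounds on the stress}\label{sec:upper}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we prove the upper bounds in Theorems \ref{thm:max} and \ref{thm:tail}. They are derived in subsection \ref{subsec:upper} from a decay estimate and a comparison principle, whose proofs occupy the two subsections after it. Objects associated with a second configuration $\omega'$ are marked by a prime.

\subsection{Comparison with a typical configuration}\label{subsec:upper}

For a matrix field $g$, let $v_g\in V$ be the solution, unique up to constants, of
\begin{equation}\label{vg}
\la v_g,w\ra=\int g:\nabla w\quad\text{for all } w\in V.
\end{equation}
Then $\|\nabla v_g\|\lesssim\|g\|$.

\begin{lemma}\label{lem:decay}
There is $\alpha\in(0,1/2]$ with the following property. Let $C\le r_*\le\rho\le L/100$, and suppose that all dyadic $r\in[r_*,L/100]$ are regular. Then
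\begin{equation}\label{inner}
X(0)\lesssim(r_*/\rho)^\alpha\|\nabla u\|_{B_\rho}.
\end{equation}
If $g$ is supported in $B_\rho$ and $\|g\|\le1$, then
\begin{equation}\label{outer}
\|\nabla v_g\|_{\Tbb\setminus B_r}\lesssim(\rho/r)^\alpha\quad\text{for } r\ge\rho.
\end{equation}
\end{lemma}

Put $\beta=\alpha/4$. We call a nondecreasing function $m:[2,\infty)\to[1,\infty)$ a \emph{majorant} if $m(sr)\le C_ms^\beta m(r)$ for all $s\ge1$, and
\begin{equation}\label{typX}
\Pbb\big(X(z)\le m(2+|z|)\text{ for all }z\big)\ge9/10.
\end{equation}

\begin{prop}\label{prop:comp}
Let $m$ be a majorant, and let $\Acal$ be an event with $\Pbb(\Acal)\ge1/2$. Let $t\ge C$ and $t^{20}\le\rho\le L/100$. Outside an event of probability $Ce^{-t}$, the configuration $\omega$ has the following property. For every $g$ supported in $B_\rho$ with $\|g\|\le1$, there is $\omega'\in\Acal$ such that
\begin{equation}\label{comp}
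\Big|\int g:(\nabla u-\nabla u')\Big|\lesssim t^\gamma(\log\rho)^9m(\rho).
\end{equation}
The implied constant depends on $m$ only through $C_m$.
\end{prop}

The field $g$ may depend on $\omega$, so \eqref{comp} can be applied to norms of $\nabla u$. This gives the main result of the section.

\begin{theorem}\label{thm:upper}
The function $m(r)=C(\log r)^C$ is a majorant. For $C\le t\le L^{1/100}$,
\begin{equation}\label{uptail}
\Pbb\big(X(0)>t^\gamma(\log t)^C\big)\le Ce^{-t}.
\end{equation}
\end{theorem}

\begin{proof}
Let $M\ge1$ be the least number such that $Mr^\beta$ is a majorant. Here $C_m=1$, and $M\lesssim L^{d/2}$ by \eqref{energy}. We first show that $M\lesssim1$.

Let $C\le t\le L^{1/100}$ and $\rho=t^{20}M^{1/d}$, so that $\rho\lesssim L^{7/10}$. By \eqref{energy}, the event $\Acal=\{\|\nabla u\|_{B_\rho}\le C\rho^{d/2}\}$ has probability at least $1/2$. Apply Proposition \ref{prop:comp} with $g=1_{B_\rho}\nabla u/\|\nabla u\|_{B_\rho}$. With probability at least $1-Ce^{-t}$,
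$$
\|\nabla u\|_{B_\rho}\lesssim\rho^{d/2}+t^\gamma M\rho^{\alpha/2}.
$$
Lemma \ref{lem:geom} (ii) allows us to use \eqref{inner} with $r_*=t^{20}$. So, with probability at least $1-Ce^{-t}$,
$$
X(0)\lesssim t^C\big(M^{1/2}+M\rho^{-\alpha/2}\big)\lesssim t^CM^{1-\alpha/(2d)}.
$$
The same holds for each $X(z)$. Take $t=C+(d+1)\log(2+|z|)$ and sum the exceptional probabilities over $z$. With probability at least $9/10$,
\begin{equation}\label{boot}
X(z)\lesssim M^{1-\alpha/(2d)}\big(\log(2+|z|)\big)^C\quad\text{for all }z.
\end{equation}
The minimality of $M$ gives $M\lesssim M^{1-\alpha/(2d)}$, so $M\lesssim1$. Now \eqref{boot} is the first assertion.

For \eqref{uptail}, apply Proposition \ref{prop:comp} again, with this logarithmic majorant, $\rho=t^{20}$, $\Acal=\{X(0)\le C\}$ and $g=1_{Q_0}\nabla u/X(0)$.
\end{proof}

The upper bound in Theorem \ref{thm:tail} is a restatement of \eqref{uptail}. The one in Theorem \ref{thm:max} follows by taking $t=(d+1)\log L$ and summing over the $L^d$ cells.

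For the lower bounds we need a description of a typical configuration. Let $\varphi_z$ be the mean of $\varphi=u-Ex$ over $Q_z$.

\begin{cor}\label{cor:typ}
There is $C_1$ such that, for $C\le n\le L^{1/3}$ and $\Theta=(\log n)^{C_1}$, the following holds with probability at least $1-1/n$. Every component of the contact graph which meets $B_{10n}$ has at most $\Theta$ points, and
$$
X(z)+|\varphi_z-\varphi_0|\le\Theta\quad\text{for }|z|\le10n.
$$
\end{cor}

\begin{proof}
The bounds on the components and on $X$ follow from Lemma \ref{lem:geom} (i) and \eqref{uptail} with $t=C\log n$.

Let $F$ be a component of $\varphi_z-\varphi_0$. Comparing means over dyadic balls by Poincar\'e's inequality, we can write $F=\int g:\nabla\varphi$, where $g$ is deterministic, supported in $B_{40n}$, and $\|g\|\lesssim\log n$. Let $F_*$ be a median of $F$. Apply Proposition \ref{prop:comp} with $\rho=40n+t^{20}$, once to $\{F\le F_*\}$ and once to $\{F\ge F_*\}$. We obtain
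$$
\Pbb\big(|F-F_*|>t^\gamma(\log(n+t))^C\big)\le Ce^{-t},\qquad C\le t\le L^{1/100}.
$$
Since $|F|\le L^C$, it follows that $\Ebb|F-F_*|\le(\log n)^C$. But $\Ebb F=0$ by translation invariance, so $|F_*|\le(\log n)^C$. Take $t=C\log n$ and sum over $z$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:decay}}

We first construct a cut-off function which is constant on each cluster. Let $r$ be large and regular, and let $\Omega_r=B_{2r}\setminus B_r$. Take a smooth $\eta_0$ with values in $[0,1]$ and $|\nabla\eta_0|\lesssim1/r$, which equals $1$ in $B_{4r/3}$ and $0$ outside $B_{5r/3}$. Choose a point $x_K$ in each cluster, and put
$$
\eta=\eta_0+\sum_{K\in\Kcal}\eta_K\big(\eta_0(x_K)-\eta_0\big).
$$
By regularity, the clusters meeting $B_{3r}$ have diameter $O(r^{1/2})$. So $\eta=1$ in $B_r$, $\eta=0$ outside $B_{2r}$, and $0\le\eta\le1$. Moreover, $|\nabla\eta|\lesssim\Lambda(z)/r$ in $Q_z$, whence $\|\nabla\eta\|_{L^{2d}}\lesssim r^{-1/2}$.

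Let $v$ be $u$ or $v_g$. By the inequalities of H\"older, Sobolev (with exponent $2d/(d-1)$) and Korn in $\Omega_r$, there is a rigid motion $\Psi$ such that
\begin{equation}\label{KS}
\|(v-\Psi)\otimes\nabla\eta\|+\|\nabla(v-\Psi)\|_{\Omega_r}\lesssim\|\hatna v\|_{\Omega_r}.
\end{equation}
Since $\eta$ is constant on each cluster, $\eta(v-\Psi)\in V$.

Take $v=u$ and test \eqref{EL} with $\eta(u-\Psi)$. By \eqref{KS} we get $\|\hatna u\|_{B_r}^2\lesssim\|\hatna u\|^2_{\Omega_r}$. Hence $\|\hatna u\|^2_{B_r}\le\theta\|\hatna u\|^2_{B_{2r}}$ with a constant $\theta<1$. Iteration gives, for some $\alpha\in(0,1/2]$,
$$
\|\hatna u\|_{B_r}\lesssim\big(\max(r,r_*)/\rho\big)^\alpha\|\nabla u\|_{B_\rho},\qquad 1\le r\le\rho.
$$
By Korn's inequality, the means of $\nabla u$ over $B_r$ and $B_{2r}$ differ by at most $Cr^{-d/2}\|\hatna u\|_{B_{2r}}$. Therefore, with the sum over dyadic $r$,
$$
X(0)\lesssim\sum_{1\le r\le\rho}r^{-d/2}\|\hatna u\|_{B_r}+\rho^{-d/2}\|\nabla u\|_{B_\rho}.
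$$
This proves \eqref{inner}.

Now take $v=v_g$ and a dyadic $r\in[\rho,L/100]$. Put $I(r)=\|\hatna v\|^2_{\Tbb\setminus B_r}$, and test \eqref{vg} with $w=v-\eta(v-\Psi)$. In $B_r$ we have $w=\Psi$, and $|\nabla\Psi|\lesssim r^{-d/2}$ by \eqref{KS}. So the right-hand side of \eqref{vg} is $O((\rho/r)^{d/2})$, and
$$
I(2r)\lesssim I(r)-I(2r)+(\rho/r)^{d/2}.
$$
Iteration gives $I(r)\lesssim(\rho/r)^{2\alpha}$, after decreasing $\alpha$ if necessary. Finally, Korn's inequality on $\Tbb$ and \eqref{KS} give
$$
\|\nabla v\|^2_{\Tbb\setminus B_{2r}}\le\|\nabla w\|^2\lesssim\la w,w\ra\lesssim I(r).
$$
This proves \eqref{outer}, since the diameter of $\Tbb$ is $O(L)$. \qed

\subsection{Proof of Proposition \ref{prop:comp}}

The restrictions of $\omega$ to the cells are independent. Let $\Delta=\Delta(\omega,\omega')$ be the set of cells in which $\omega$ and $\omega'$ differ. Talagrand's convex distance inequality \cite[Theorem 4.1.1]{Tal} states the following. If $\Gcal$ is an event, then outside a set of probability at most $e^{-t}/\Pbb(\Gcal)$,
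\begin{equation}\label{Tal}
\min_{\omega'\in\Gcal}\ \sum_{z\in\Delta(\omega,\omega')}a_z\le2\sqrt t\,\Big(\sum_za_z^2\Big)^{1/2}\quad\text{for all weights } a_z\ge0.
\end{equation}
We take for $\Gcal$ the intersection of $\Acal$ with the events in \eqref{typLambda} and \eqref{typX}, so that $\Pbb(\Gcal)\ge3/10$. Fix an $\omega$ which satisfies \eqref{Tal} and the conclusions of Lemma \ref{lem:geom} (ii). No cluster is removed from $\omega$ or from any $\omega'\in\Gcal$.

Put
$$
\ell_z=A\log(\rho+|z|),\qquad m_z=m(\rho+|z|),
$$
and regard $\ell$ and $m$ as functions constant in each cell. They vary by bounded factors over distances $C(\rho+|z|)^{1/2}$, and in particular over each $\widehat K$. We write $\ell_K$ and $m_K$ for their values in any cell of $\widehat K$. Every $\omega'\in\Gcal$ satisfies
\begin{equation}\label{good}
\Lambda'(z)\le\ell_z,\qquad X'(z)\le m_z.
\end{equation}
Call $K\in\Kcal$ \emph{large} if $|K|>\ell_z$ for some cell $z$ of $\widehat K$, and \emph{small} otherwise. Let $Z$ be the set of all cells of the large clusters. By \eqref{good}, a large cluster does not belong to $\Kcal'$ for any $\omega'\in\Gcal$.

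\medskip
\noindent{\sl Step 1. The total size of the large clusters.} We show that
\begin{equation}\label{total}
\sum_{K\text{ large}}|K|\,\ell_K^{-2d}\lesssim\sum_{z\in Z}\ell_z^{-2d}\lesssim t.
\end{equation}

Let $\omega'\in\Gcal$, $K\in\Kcal\setminus\Kcal'$ and $x\in K$. We claim that $\widehat K$ contains a cell of $\Delta$ within distance $C\ell_K$ of $x$. If $x\notin P'$, then $\omega$ and $\omega'$ differ within distance $r_0$ of $x$. Otherwise let $K'\ne K$ be the cluster of $x$ in $P'$, and let $K_0\subset K\cap K'$ be its component in $P\cap P'$. Then $K_0$ is a proper subset of $K$ or of $K'$. So some point which belongs to exactly one of $P$ and $P'$ is at distance less than $3$ from $K_0$. Hence $\widehat K\cap\widehat{K'}$ contains a cell of $\Delta$, and the claim follows from \eqref{good}. The same argument shows that $\widehat{K'}$ contains a cell of $\Delta$ whenever $K'\in\Kcal'\setminus\Kcal$.

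Take $a_z=\ell_z^{-d}1_Z(z)$, and let $\omega'$ be a minimizer in \eqref{Tal}. Every $z\in Z$ is within distance $C\ell_z$ of $\Delta\cap Z$. Therefore
$$
\sum_za_z^2\lesssim\sum_{z\in\Delta\cap Z}\ell_z^{d}\,\ell_z^{-2d}\le2\sqrt t\,\Big(\sum_za_z^2\Big)^{1/2},
$$
which is \eqref{total}.

\medskip
\noindent{\sl Step 2. Correction on the large clusters.} Let $\omega'\in\Gcal$ be arbitrary. We construct a family $\Bcal\subset\Kcal$ containing the large clusters, and a field $\psi_0$, with the following properties. The field $u'+\psi_0$ is constant on each ball of each $K\in\Bcal$. The field $\psi_0$ vanishes on the balls of the other clusters in $\Kcal$. Finally,
\begin{equation}\label{psi0}
\Big\|\frac{\nabla\psi_0}{\ell^9m}\Big\|\lesssim t^\gamma.
\end{equation}
This is the only step which distinguishes the cases in \eqref{gamma}. Let $f(x)$ be the mean of $u'$ over $B_1(x)$. By \eqref{good},
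$$
|\nabla f|\lesssim m,\qquad\|u'-f\|_{H^1(Q_z)}\lesssim m_z.
$$

\smallskip
\emph{Model {\rm(O)}, $d=3$.} Let $\Bcal$ consist of the large clusters, and put $\psi_0=\sum_{K\in\Bcal}\Pi_Ku'$. By \eqref{Pi}, $\|\nabla\Pi_Ku'\|^2\lesssim|K|^3m_K^2$. So the square of the norm in \eqref{psi0} is at most $C\sum_{K\in\Bcal}(|K|\ell_K^{-6})^3\lesssim t^3$.

\smallskip
\emph{Model {\rm(S)}, $d=3$.} Let $\Bcal$ be the same, and put
$$
\psi_0=\sum_{K\in\Bcal}\Big[\eta_K(f-u')+\sum_{x\in K}\chi_{B_1(x)}\big(f(x)-f\big)\Big].
$$
Then $u'+\psi_0=f(x)$ on the ball with center $x$. By Lemma \ref{lem:gap} (ii), $\|\nabla\psi_0\|^2_{Q_z}\lesssim k_zm_z^21_Z(z)$. Since $k_z\le\ell_z+(k_z-\ell_z)_+$, it follows from \eqref{total} and \eqref{ksum} that the square of the norm in \eqref{psi0} is $O(t)$.

\smallskip
\emph{Both models, $d=2$.} Enclose each $\widehat K$, $K$ large, in a closed disk of radius $C|K|$. We use the ball construction \cite[Theorem 4.2]{SS}. For a time $\tau\in[0,1]$, every disk is dilated about its center at the rate $r'=r$. Whenever two disks meet, at time $0$ or later, they are replaced by a disk which contains both and whose radius is at most the sum of their radii. At each time we obtain disjoint disks, and their union increases with $\tau$.

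The radius of a final disk is at most $e$ times the sum of the radii of the initial disks in it. By \eqref{total}, a final disk with center $x$ and radius $r$ thus satisfies $r\lesssim t(\log(\rho+|x|+r))^4$. Hence $r\lesssim(\rho+|x|)^{1/2}$. In particular, the disks do not wrap around the torus, and $\ell$ and $m$ are nearly constant on each of them. If the final disks have radii $r_j$, and $\ell\approx\ell_j$ on them, then
\begin{equation}\label{disks}
\ell_j\lesssim r_j,\qquad\sum_jr_j\ell_j^{-4}\lesssim t.
\end{equation}

Let $f_\tau$ equal $f$ outside the disks at time $\tau$, and equal the value of $f$ at the center inside each of them. The jump of $f_\tau$ across a circle of radius $r$ is $O(rm)$. This circle moves with speed $r$, and the annuli swept by the circles are disjoint. So the average $\tilde f=\int_0^1f_\tau\,d\tau$ satisfies $|\nabla\tilde f|\lesssim m$. It is constant on each large cluster, and it equals $f$ outside the final disks.

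Let $\chi$ be a cut-off function with $|\nabla\chi|\le1$ which equals $1$ on the final disks and $0$ at distance $1$ from them. Put
$$
u''=u'+\chi(f-u')+\tilde f-f.
$$
Then $u''=\tilde f$ on the final disks, and $\|\nabla u''\|_{Q_z}\lesssim m_z$. Let $\Bcal$ consist of the clusters having a ball which meets the support of $\chi$, and put
$$
\psi_0=u''-u'+\sum_{K\in\Bcal,\ K\text{ small}}\Pi_Ku''.
$$
This field is supported within distance $C\ell_j$ of the final disks, and $\|\nabla\psi_0\|_{Q_z}\lesssim\ell_z^{3/2}m_z$ by \eqref{Pi}. By \eqref{disks}, the square of the norm in \eqref{psi0} is at most $C\sum_j(r_j\ell_j^{-4})^2\lesssim t^2$.

\medskip
\noindent{\sl Step 3. Comparison of the two solutions.} Let $v=v_g$ be defined for $\omega$, and let $G=|\nabla v|+|g|$. Summing \eqref{outer} over dyadic annuli and using $\beta<\alpha$, we obtain
\begin{equation}\label{G}
\|G\ell^9m\|\lesssim(\log\rho)^9m(\rho).
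\end{equation}
For $\omega'\in\Gcal$ put
$$
\psi=\psi_0+\sum_{K\in\Kcal\setminus(\Kcal'\cup\Bcal)}\Pi_Ku',\qquad
\psi'=\sum_{K\in\Kcal'\setminus\Kcal}\Pi_Kv.
$$
Then $u'+\psi$ is admissible for $\omega$, and $v+\psi'\in V'$. Test \eqref{vg} with $u-u'-\psi\in V$. Since $\la u,v\ra=0$ and $\la u',v+\psi'\ra=0$, we get
\begin{equation}\label{identity}
\int g:(\nabla u-\nabla u')=\la u',\psi'\ra-\la v,\psi\ra+\int g:\nabla\psi.
\end{equation}
By \eqref{psi0} and \eqref{G}, the contribution of $\psi_0$ to \eqref{identity} satisfies \eqref{comp}.

Every other cluster $K$ occurring in $\psi$ or $\psi'$ has $|K|\lesssim\ell_K$, and by Step 1 the set $\widehat K$ contains a cell $z\in\Delta$. By \eqref{Pi} and \eqref{good}, its contribution is at most a constant times
$$
|K|\,\|\nabla u'\|_{\widehat K}\|G\|_{\widehat K}\lesssim a_z:=\ell_z^{3/2}m_z\|G\|_{B_{C\ell_z}(z)}.
$$
The weights $a_z$ do not depend on $\omega'$, and $\sum_za_z^2\lesssim\|G\ell^9m\|^2$. Let $\omega'$ be a minimizer in \eqref{Tal} for these weights. Then the total contribution of these clusters is $O(\sqrt t\,(\log\rho)^9m(\rho))$. Since $\gamma\ge1/2$, the proof is complete. \qed

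%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Kinked chains and optimality of the exponents}\label{sec:lower}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we prove the lower bounds. We construct a chain of inclusions with several kinks. Because of the kinks, the chain can follow the surrounding medium at a small cost in energy, and so it does. But it can change its length only at the kinks, and this forces a large stress at one of them. No explicit solution in the random medium is required.

\subsection{Construction of the chain and the lower bounds}

Choose orthogonal unit vectors $e$ and $e'$ with $e\cdot Ee\ne0$. For a large integer $b$ put
$$
J=\lceil(\log b)^{A_1}\rceil,\qquad n=Jb,\qquad\vartheta=b^{1-d/2}/100,
$$
where $A_1$ is a large constant to be chosen. The \emph{kinks} are the indices $q=jb$, $1\le j\le J-1$. Define reference points $\bar c_0=0,\bar c_1,\dots,\bar c_n$ by $\bar c_{i+1}-\bar c_i=2e$, except that at each kink
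$$
\bar c_q-\bar c_{q-1}=2(e\cos\vartheta+e'\sin\vartheta),\qquad
\bar c_{q+1}-\bar c_q=2(e\cos\vartheta-e'\sin\vartheta).
$$
All $\bar c_i$ other than the $\bar c_q$ lie on the segment $\Gamma$ from $\bar c_0$ to $\bar c_n$.

The set $H$ of \emph{hinges} is $\{0,\dots,n-1\}$, with one exception. In model (O) with $d=3$, it consists only of the indices $q-2$, $q-1$ and $q$, for all kinks $q$. Put $\epsilon=n^{-10}$ if $d=2$, and $\epsilon=e^{-|H|n}$ if $d=3$. In both dimensions
\begin{equation}\label{stiff}
\kappa(\epsilon)\gtrsim|H|\,n^{d-2}.
\end{equation}

Let $U$ be the $(r_0+10)$-neighborhood of $\Gamma$. Let $\Ecal$ be the event that $\omega\cap U$ consists exactly of points $c_0,\dots,c_n$ such that
$$
|c_0|<n^{-10},\qquad|(c_{i+1}-c_i)-(\bar c_{i+1}-\bar c_i)|<2n^{-10},
$$
and
$$
2<|c_{i+1}-c_i|<2+\epsilon\ \text{ for } i\in H,\qquad|c_{i+1}-c_i|<2\ \text{ for } i\notin H.
$$
On $\Ecal$ all $c_i$ belong to $P$, and they form a cluster, which we call the chain. Write $D_i=B_1(c_i)$ and $p_i=(c_i+c_{i+1})/2$.

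Placing the points one after another, we see that $\Pbb(\Ecal)\ge e^{-Cn\log n}\epsilon^{|H|}$. So $-\log\Pbb(\Ecal)$ is $O(n\log n)$ if $d=2$. If $d=3$, it is $O(n^3)$ in model (S) and $O(J^2n+n\log n)$ in model (O). In every case
\begin{equation}\label{probE}
\Pbb(\Ecal)\ge\exp\big(-b^{d/(2\gamma)}(\log b)^C\big).
\end{equation}

\begin{prop}\label{prop:chain}
There is $A_1$ such that the following holds if $b$ is large and $n\le L^{1/3}$. Conditionally on $\Ecal$, with probability at least $1-1/n$,
\begin{equation}\label{hot}
\max_{|z|\le3n}\Sigma(z)\ge cb^{d/2}.
\end{equation}
\end{prop}

\begin{proof}[Proof of the lower bounds in Theorems \ref{thm:max} and \ref{thm:tail}]
Given $s$, choose $b\approx s^{2/d}$ with $cb^{d/2}>s$. Proposition \ref{prop:chain} and translation invariance give $\Pbb(\Sigma(0)>s)\gtrsim n^{-d}\,\Pbb(\Ecal)$. With \eqref{probE}, this proves Theorem \ref{thm:tail}.

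For Theorem \ref{thm:max}, let $b$ be the largest integer for which the right-hand side of \eqref{probE} is at least $L^{-1/2}$. Then $b^{d/2}\ge(\log L)^\gamma(\log\log L)^{-C}$ and $n\le(\log L)^C$. Choose $L$ disjoint lattice translates of $U$. Let $N$ be the number of them for which the translate of $\Ecal$ occurs, and let $N'$ be the number for which it occurs but the translate of \eqref{hot} fails.

The variable $N$ is binomial with $\Ebb N\ge\sqrt L$, and $\Ebb N'\le\Ebb N/n$. By the inequalities of Chebyshev and Markov, $N'<\frac12\Ebb N<N$ with probability at least $1-4/\sqrt L-2/n$. On this event $\max_z\Sigma(z)\ge cb^{d/2}$.
\end{proof}

\subsection{A motion of the chain with small energy}

\begin{lemma}\label{lem:trial}
On $\Ecal$ there is a field $\zeta$, supported within distance $2b$ of $\Gamma$, such that $Ex+\zeta$ is a rigid motion on each $D_i$ and
$$
\|\nabla\zeta\|^2\lesssim Jb^d\log b.
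$$
\end{lemma}

\begin{proof}
Put $x_j=p_{jb-1}$ and $T_j=Ex_j$ for $1\le j\le J-1$, and put $T_0=0$. Let $h$ be a Lipschitz function which equals $0$ on $(-\infty,-1/2]$ and $1$ on $[1/2,\infty)$. Define
$$
f_0(x)=\sum_{j=1}^{J-1}(T_j-T_{j-1})\,h\Big(\frac{e\cdot(x-x_j)}{1+|x-x_j|}\Big).
$$
Let $q=jb$. The $j$-th factor $h$ equals $0$ on $D_i$ for $i\le q-2$ and at $p_{q-2}$. It equals $1$ on $D_i$ for $i\ge q+1$ and at $p_q$. So $f_0$ is constant on every ball of the chain other than the $D_{q-1}$ and $D_q$, and
$$
f_0(p_{q-2})=T_{j-1},\qquad f_0(p_q)=T_j.
$$
Within distance $2b$ of $\Gamma$, the $j$-th factor is locally constant outside $B_{Cb}(x_j)$. In this region we therefore have $|f_0-Ex|\lesssim b$ and
$$
|\nabla f_0|\lesssim\sum_{j:\,|x-x_j|\le Cb}\frac{b}{1+|x-x_j|}.
$$
Let $\chi$ be a cut-off function with $|\nabla\chi|\le1/b$ which equals $1$ within distance $b$ of $\Gamma$ and $0$ beyond distance $2b$. Then $\|\nabla(\chi(f_0-Ex))\|^2\lesssim Jb^d\log b$.

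It remains to move the two balls at each kink. The angle between $p_{q-1}-p_{q-2}$ and $p_q-p_{q-1}$ is $\vartheta/2+O(n^{-10})$. So there is a vector $W_j$ with $|W_j-T_j|\lesssim b/\vartheta$ such that
$$
(W_j-T_{j-1})\cdot(p_{q-1}-p_{q-2})=0,\qquad(T_j-W_j)\cdot(p_q-p_{q-1})=0.
$$
By these two identities there are rigid motions $\Phi_{q-1}$ and $\Phi_q$, with gradients $O(b/\vartheta)$, such that
$$
\Phi_{q-1}(p_{q-2})=T_{j-1},\qquad\Phi_{q-1}(p_{q-1})=\Phi_q(p_{q-1})=W_j,\qquad\Phi_q(p_q)=T_j.
$$
Put
$$
f_1=Ex+\chi(f_0-Ex)+\sum_j\big(W_j-f_0(x_j)\big)\big(1-|x-x_j|\big)_+
$$
and
$$
\zeta=f_1-Ex+\sum_q\sum_{i=q-1}^{q}\chi_{D_i}(\Phi_i-f_1).
$$
Then $Ex+\zeta$ equals $\Phi_i$ on $D_i$ for $i=q-1,q$, and it equals $f_0$ on the other balls of the chain. For $i=q-1,q$, the function $\Phi_i-f_1$ has Lipschitz constant $O(b/\vartheta)$ near $D_i$, and it vanishes at $p_{i-1}$ and $p_i$. By Lemma \ref{lem:gap} (ii), each kink contributes $O((b/\vartheta)^2)=O(b^d)$ to $\|\nabla\zeta\|^2$.
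\end{proof}

\subsection{Proof of Proposition \ref{prop:chain}}

Let $\omega$ be conditioned on $\Ecal$. Obtain $\omega'$ from it by replacing $\omega\cap U$ with an independent Poisson sample. Then $\omega'$ is a Poisson process, so with probability at least $1-1/n$ it satisfies the conclusions of Corollary \ref{cor:typ}. We show that these imply \eqref{hot}. The exponents of $\Theta$ below do not depend on $A_1$.

\medskip
\noindent{\sl Step 1. The chain is a small perturbation.} Let $\eta$ be a cut-off function with $|\nabla\eta|\le1$ which equals $1$ within distance $2$ of $\Gamma$ and $0$ beyond distance $3$. Put
$$
u_1=u'+\zeta-\eta(\varphi'-\varphi'_0).
$$
On the chain $u_1=Ex+\zeta+\varphi_0'$, which is rigid on each $D_i$.

The other clusters of $\omega$ lie in components of the contact graph of $\omega'$. Those which come within distance $3b$ of $\Gamma$ have size $O(\Theta)$. The remaining ones are also clusters of $\omega'$, and $u_1=u'$ on them. Add $\Pi_Ku_1$ to $u_1$ for each cluster $K$ of the first kind. We obtain a field $\tilde u$ which is admissible for $\omega$. The region involved has volume $O(Jb^d)$, so Lemma \ref{lem:trial}, Corollary \ref{cor:typ} and \eqref{Pi} give
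$$
\|\nabla(\tilde u-u')\|^2\lesssim\Theta^CJb^d.
$$

Let $w=u-\tilde u\in V$ and $\psi'=\sum_{K\in\Kcal'\setminus\Kcal}\Pi_Kw$, so that $w+\psi'\in V'$. The clusters in this sum lie within distance $C\Theta$ of $\Gamma$. Hence $|\la u',\psi'\ra|\lesssim\Theta^C\sqrt n\,\|\nabla w\|$. By \eqref{EL} for $u$ and $u'$,
$$
\la w,w\ra=-\la\tilde u,w\ra=\la u',\psi'\ra-\la\tilde u-u',w\ra.
$$
It follows that $\|\nabla(u-u')\|^2\lesssim\Theta^CJb^d\le\Theta^Cn^d/J$. We now fix $A_1$ so large that, for large $b$,
\begin{equation}\label{small}
\|\nabla(u-u')\|^2\le\frac{n^d}{(\log n)^3}.
\end{equation}

\medskip
\noindent{\sl Step 2. The chain changes its length.} Let $w_i$ be the mean of $u-u'$ over $D_i$, and let $\bar w$ be its mean over $B_{5n}$. The means over $B_r(c_i)$ and $B_{2r}(c_i)$ differ by at most $Cr^{1-d/2}\|\nabla(u-u')\|_{B_{2r}(c_i)}$. Each point lies in $O(r)$ of the balls $B_{2r}(c_i)$. Summing over $i$ and over dyadic $r\le n$, we obtain
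$$
\sum_i|w_i-\bar w|^2\lesssim n^{3-d}(\log n)^2\|\nabla(u-u')\|^2\le\frac{n^3}{\log n}.
$$
So there are indices $i_1\le n/3$ and $i_2\ge2n/3$, not kinks, such that $|w_{i_2}-w_{i_1}|=o(n)$.

Let $\Psi_i$ be the rigid motion which equals $u$ on $D_i$. The mean of $u'$ over $D_i$ is $Ec_i+\varphi_0'+O(\Theta)$. Since $e\cdot Ee\ne0$, we get
$$
\big|e\cdot\big(\Psi_{i_2}(c_{i_2})-\Psi_{i_1}(c_{i_1})\big)\big|\gtrsim n.
$$
As $\nabla\Psi_i$ is skew-symmetric, $e\cdot\Psi_i$ has a constant value $a_i$ on the line $\Rbb e$. The points $c_{i_1}$ and $c_{i_2}$ are within $O(n^{-9})$ of this line, and $|\nabla\Psi_i|\lesssim n^{d/2}$ by \eqref{small} and Corollary \ref{cor:typ}. Hence
\begin{equation}\label{stretch}
|a_{i_2}-a_{i_1}|\gtrsim n.
\end{equation}

\medskip
\noindent{\sl Step 3. The change of length occurs at the kinks.} If $i\notin H$, then $D_i$ and $D_{i+1}$ overlap, so $a_{i+1}=a_i$. Let $i\in H$, let $y_i$ be the component of $p_i$ orthogonal to $e$, and put $S_i=\|\hatna u\|_{B_3(p_i)}$. We have
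$$
a_{i+1}-a_i=e\cdot(\Psi_{i+1}-\Psi_i)(p_i)-e\cdot(\nabla\Psi_{i+1}-\nabla\Psi_i)y_i.
$$
So Lemma \ref{lem:gap} (i) gives
$$
|a_{i+1}-a_i|\lesssim\big(\kappa(\epsilon)^{-1/2}+|y_i|\big)S_i.
$$
Here $|y_i|\lesssim\vartheta$ if $i=q-1$ or $i=q$ for a kink $q$, and $|y_i|\lesssim n^{-9}$ otherwise.

By \eqref{small} and Corollary \ref{cor:typ}, $\sum_iS_i^2=o(n^d)$. With \eqref{stiff} and the Cauchy--Schwarz inequality, this gives
$$
\sum_{i\in H}\big(\kappa(\epsilon)^{-1/2}+n^{-9}\big)S_i\lesssim n^{1-d/2}\Big(\sum_iS_i^2\Big)^{1/2}=o(n).
$$
Comparing with \eqref{stretch}, we conclude that
$$
n\lesssim\vartheta\sum_q(S_{q-1}+S_q)\lesssim J\vartheta\max_iS_i.
$$
Thus $\max_iS_i\gtrsim b/\vartheta\approx b^{d/2}$. Since $B_3(p_i)$ is covered by boundedly many cells, \eqref{hot} follows. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Conclusion}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

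We have determined the exponent of the size effect, and the tail of the local stress, for random composites of hard inclusions with no separation assumption. The exponent is attained by kinked chains. The different stiffness of a narrow gap in two and three dimensions accounts for the different exponents for disjoint inclusions.

Some questions are not answered here. We have not identified the powers of $\log\log L$, and the sample is periodic, so boundary effects are not included. The chains in three dimensions use exponentially narrow gaps, and we do not determine the exponent when a minimal distance is imposed. It would also be interesting to treat the equilibrium hard-sphere distribution and incompressible matrices, for which a narrow gap is much stiffer.

\appendix

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Lemma \ref{lem:geom}}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

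(i) A connected set of at most $cL$ points does not wrap around the torus, so we may work in $\Rbb^d$. By the Mecke formula, it suffices to show that the number of points in the component of an added point has an exponential tail.

In model (O), choose $\delta$ with $\nu(1+\delta)^d<\nu_c$. By scaling, the contact graph is then subcritical. For subcritical Poisson continuum percolation, the number of points in the component of a given point has an exponential tail \cite[Section 10.1]{Pen}.

In model (S), choose $\delta$ with $a:=\nu|B_{2+2\delta}\setminus B_2|<e^{-2}$. By Cayley's formula, the expected number of trees in the graph which consist of the added point and $k$ other points is at most $(k+1)^{k-1}a^k/k!\le e^{1-k}$.

Since $|K|$ is at most a constant times the number of points of $K$, the tail bound for $\Lambda(z)$ follows. Summing over $z$ gives \eqref{typLambda} for large $A$, and we take $A\ge d+1$.

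(ii) The bound on $\Lambda(z)$ follows from (i) by summing over $z$.

To estimate the probability that $r$ is regular, put $s=r^{1/10}$. Outside an event of probability $Cr^de^{-cs}$ we have $\Lambda(z)\le s$ for all $|z|\le4r$. The variables $\min(\Lambda(z),s)^{2d}$ have bounded means, and each depends only on $\omega\cap B_{Cs}(z)$. Split them into $O(s^d)$ families, each consisting of $O((r/s)^d)$ independent variables. By Hoeffding's inequality, the sum over one family exceeds $C(r/s)^d$ with probability at most
$$
\exp\big(-c(r/s)^ds^{-4d}\big)=\exp(-cr^{d/2}).
$$
So, for large $C_0$, the radius $r$ fails to be regular with probability at most $C\exp(-r^{1/20})$. The sum of these probabilities over dyadic $r\ge t^{20}$ is $O(e^{-t})$.

Finally, $\Pbb(\epsilon_z<s)\lesssim s$ by the Mecke formula, so $\Pbb(k_z>s)\lesssim e^{-s}$. Hence $Y_z=(k_z-A\log(2+|z|))_+$ satisfies
$$
\Ebb\,e^{Y_z/2}\le1+C(2+|z|)^{-A}.
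$$
Split the $Y_z$ into boundedly many families of independent variables. For each family $\Ebb\exp(\frac12\sum Y_z)\lesssim1$, and Markov's inequality gives \eqref{ksum}. \qed

\end{document}
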